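\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\Frac}{Frac}
\numberwithin{equation}{section}

\title[Flat differential equations and Gronwall's conjecture]{Flat second order differential equations\\ and Gronwall's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove {\em Gronwall's conjecture} of 1912: a planar $3$-web which is not hexagonal can be mapped onto a web of straight lines in at most one way, up to a projective transformation. Equivalently, a flat second order ODE is determined by any non-hexagonal $3$-web of its solutions. The proof covers smooth and holomorphic webs. It rests on a valuation argument in the differential fields of the dual curves.

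We then remove all differentiability assumptions: a homeomorphism of plane domains which takes three transverse foliations by lines to foliations by lines is projective, unless the lines belong to one cubic curve of the dual plane. We also extend the uniqueness theorem to irreducible $(n+1)$-webs of hypersurfaces in every dimension $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview of the uniqueness problem}
A real or complex ordinary differential equation
\begin{equation}\label{ODE}
y''=F(x,y,y')
\end{equation}
is {\em flat} if local point transformations take it to $y''=0$, that is, take its solutions to straight lines. Flat equations are characterized by the vanishing of the two basic invariants of Tresse \cite{tresse}. Kossovskiy and Zaitsev \cite{KZ} constructed a complete convergent normal form for all equations \eqref{ODE}, with a normalizing map that is unique up to projective symmetries of the model. For a flat equation, this uniqueness is the classical fact that the two-parameter family of solutions can be straightened in only one way, modulo $PGL_3$. The present paper determines how much of the family is needed for this rigidity.

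A flat equation is cubic in $y'$, so four transverse one-parameter families of solutions determine it. Two families never suffice, since every map $(x,y)\mapsto (f(x),g(y))$ preserves the horizontal and the vertical lines. The remaining case is that of three families.

A {\em $3$-web} $\W$ on a surface $U$ is a triple of pairwise transverse foliations by curves. Unless stated otherwise, all data are either real and $C^\infty$, or holomorphic. A {\em linearization} of $\W$ is a local diffeomorphism $\varphi:U\to\PP^2$ which maps every leaf into a line. The linearizations $\varphi$ and $g\circ\varphi$, where $g\in PGL_3$, are called {\em equivalent}. Locally, the equivalence classes correspond to the flat equations having all leaves of $\W$ among their solutions.

The web is {\em hexagonal} if, near each point, its foliations have submersive first integrals with
\begin{equation}\label{sum}
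t_1+t_2+t_3=0.
\end{equation}
In terms of arbitrary submersive first integrals $u$, $v$ and $w=w(u,v)$, this is equivalent to the vanishing of the Blaschke curvature:
\begin{equation}\label{curv}
\partial_u\partial_v\log\frac{w_u}{w_v}=0 .
\end{equation}
By the theorem of Graf and Sauer \cite{GS}, a $3$-web of straight lines is hexagonal if and only if, locally, its lines lie on one (possibly reducible) cubic curve of the dual plane. See \cite{BB,PP} for these facts. In particular, a hexagonal web has infinitely many inequivalent local linearizations.

\medskip
\noindent{\bf Example.} The map $(x,y)\mapsto(e^x,e^y)$ is not projective, but it takes the lines $x=c$, $y=c$ and $y-x=c$ to lines. These lines are common solutions of the two flat equations $y''=0$ and $y''=y'-y'^2$, the first family having infinite slope.
\medskip

In his memoir on nomograms, Gronwall \cite{gronwall} formulated the statement now known as Gronwall's conjecture, or the fundamental problem of nomography:

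\medskip
{\em A non-hexagonal $3$-web has at most one linearization, up to equivalence.}
\medskip

Bol \cite{bol} proved that there are at most $17$ classes of linearizations, and the bound $16$ is due to Bor\r{u}vka \cite{boruvka}. Grifone, Muzsnay and Saab \cite{GMS} and Goldberg and Lychagin \cite{GL} obtained the bound $15$. In the 1960s the bound $11$ was announced by Vaona, and a proof of the conjecture by Smirnov, but the later literature treats the conjecture as open. It has been proved by Wang \cite{wang} for webs whose curvature vanishes to order three at a point, and by Agafonov for webs with an infinitesimal symmetry \cite{ag1} and for webs with two pencils of lines \cite{ag2}. The usual approach is to compute the compatibility conditions of an overdetermined system of PDEs. In the general case this leads to a very large elimination problem.

\subsection{Uniqueness of linearization}
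Our main result is the conjecture in full.

\begin{theorem}\label{main}
Let $\W$ be a $C^\infty$ (resp.\ holomorphic) $3$-web on a connected real (resp.\ complex) surface. If $\W$ has two inequivalent linearizations, then $\W$ is hexagonal.
\end{theorem}

Thus two distinct flat equations \eqref{ODE} can share a $3$-web of solutions only if the web is hexagonal. In Gronwall's language, a relation between three variables which cannot be brought to the form \eqref{sum} has at most one alignment chart, up to a projective transformation. The following consequences are immediate.

\begin{corollary}
{\rm (a)} Every equivalence between two non-hexagonal $3$-webs of lines on connected domains is projective.

{\rm (b)} Suppose that a $3$-web is locally linearizable and is not hexagonal on any open set. Then its local linearizations form a flat projective structure, invariant under all symmetries of the web. If the surface is simply connected, the web has a global linearization.
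\end{corollary}

\begin{remark}\label{exceptional}
Theorem \ref{main} also describes all non-projective local maps $h$ which take a $3$-web of lines to a $3$-web of lines. Both webs are dual to cubics, and their first integrals \eqref{sum} are related by
$$\tilde t_i\circ h=ct_i+c_i,\qquad c\ne0,\quad c_1+c_2+c_3=0.$$
Indeed, if $\sum f_i(t_i)=0$ whenever $\sum t_i=0$, then the derivatives $f_i'$ are all equal to the same constant.
\end{remark}

\subsection{Continuous webs}
The uniqueness problem makes sense with no derivatives at all.

\begin{definition}
A {\em continuous linear $3$-web} on a domain $U\subset\RR^2$ assigns to each $z\in U$ three distinct lines $\ell_1(z),\ell_2(z),\ell_3(z)$ through $z$, depending continuously on $z$. We require $\ell_i$ to be constant on the component of $\ell_i(z)\cap U$ containing $z$. These components are the {\em leaves}.
\end{definition}

\begin{theorem}\label{top}
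Let $\W$ be a continuous linear $3$-web on a connected open set $U\subset\RR^2$. Let $h:U\to\RR^2$ be a continuous injective map which takes every leaf into a line. If $h$ is not projective, then all lines of $\W$ lie on one cubic curve of the dual plane, and both $\W$ and $h$ are real-analytic.
\end{theorem}

This is a form of the fundamental theorem of projective geometry with the smallest possible number of families of lines, and with the exact list of exceptions. Results for four families go back to Kasner \cite{kasner} and Prenowitz \cite{prenowitz}.

\subsection{Webs of hypersurfaces}
An {\em $(n+1)$-web} on $(\CC^n,0)$ consists of $n+1$ holomorphic foliations with first integrals $u_0,\dots,u_n$, any $n$ of which are coordinates. A linearization is a germ of a biholomorphism to $\PP^n$ which maps the leaves into hyperplanes. Fixing $n-2$ of the $u_i$ gives a surface with a $3$-web. The $(n+1)$-web is {\em hexagonal} if all these $3$-webs are hexagonal. It is {\em reducible} if the relation between the $u_i$ can be written as
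$$f(u_i:\ i\in I)=g(u_j:\ j\notin I),\qquad 2\le |I|\le n-1.$$

\begin{theorem}\label{higher}
A holomorphic $(n+1)$-web on $(\CC^n,0)$, $n\ge2$, which is neither hexagonal nor reducible has at most one linearization, up to $PGL_{n+1}$.
\end{theorem}

\begin{remark}
Reducible webs have to be excluded. Take a non-hexagonal web of lines in the $(x,z)$-plane with first integrals $x,u_0,u_1$. Then $u_0,u_1,y,x+y$ define a non-hexagonal web of planes in $\CC^3$. Where $x+2y\ne0$, the map $(x,y,z)\mapsto(x,y(x+y),z)$ is a second linearization.
\end{remark}

\subsection{Overview of the method}
As in \cite{KZ}, we pass from an equation to its space of solutions. For a flat equation this is the dual plane, and a foliation by solutions is a curve in it. A web with two linearizations therefore gives three curves in a product of two dual planes.

The difference of the two flat equations is a cubic polynomial in $y'$ whose roots are the slopes of the web. This cubic is classical, see \cite{boruvka}. We use only the fact that {\em the third root of a cubic is a rational function of the other two roots and the coefficients}. It follows that the jets of each dual curve are rational functions of the jets of the other two (Section 2). The main new point is that this property alone forces hexagonality.

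\begin{theorem}\label{fields}
Let $k$ be an algebraically closed field of characteristic zero. Let $u,v,w\in k[[x,y]]$ vanish at $0$ and have pairwise independent differentials there. Let
$$k(u)\subset K_1\subset k((u)),\quad k(v)\subset K_2\subset k((v)),\quad k(w)\subset K_3\subset k((w))$$
be fields closed under $d/du$, $d/dv$, $d/dw$, respectively. Suppose that their composita in $\Frac k[[x,y]]$ satisfy
$$K_1K_2=K_1K_3=K_2K_3.$$
Then, in the coordinates $(u,v)$, we have $w_u/w_v=fg$ with $f\in K_1$ and $g\in K_2$.
\end{theorem}

Informally, a zero of $w_u/w_v$ which moves with both variables would be a branch point of the correspondence $u\mapsto w$, and a birational correspondence cannot branch. The dual curves are only germs, so we cannot reach such a zero by analytic continuation. We find it instead as a discrete valuation on $K_1\otimes_k K_2$. This is done in Section 3, which ends with the proof of Theorem \ref{main}. Theorems \ref{top} and \ref{higher} are proved in Sections 4 and 5.

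Besides \eqref{curv} and the Graf--Sauer theorem, we use the local fundamental theorem of projective geometry: a homeomorphism of real plane domains, or a biholomorphism of domains in $\CC^n$, $n\ge 2$, which takes all line segments into lines is projective.

\section{Dual curves and their differential fields}

Consider a $3$-web with two linearizations. Near a given point we use the first one as a coordinate system $(x,y)$, so that the leaves are straight. The second one becomes a map $h=(X,Y)$. We choose affine coordinates in which the given point and its image are the origin, and no leaf near the origin is vertical, in the source or in the target.

Label a leaf of the $i$-th foliation by the ordinate $u_i$ of its intersection with $\{x=0\}$. The leaf and its image have equations
\begin{equation}\label{lines}
y=p_i(u_i)\,x+u_i,\qquad Y=P_i(u_i)\,X+Q_i(u_i).
\end{equation}
We call $\Gamma_i(u_i):=(p_i,P_i,Q_i)$ the $i$-th {\em dual curve}. For $i\ne j$ we have $p_i\neq p_j$, $P_i\ne P_j$, and
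\begin{equation}\label{meet}
x=\frac{u_j-u_i}{p_i-p_j},\qquad X=\frac{Q_j-Q_i}{P_i-P_j}.
\end{equation}

For a constant $p$ put $D_p:=\partial_x+p\,\partial_y$ and
\begin{equation}\label{S}
S(p):=D_pX\cdot D_p^2Y-D_pY\cdot D_p^2X=S_3p^3+S_2p^2+S_1p+S_0 .
\end{equation}
The $S_j$ are polynomials in the first and second derivatives of $h$. The curves which $h$ takes to lines are the solutions of
$$(X_xY_y-X_yY_x)\,y''+S(y')=0.$$
Hence $S$ vanishes on a connected open set if and only if $h$ is projective there. The leaves are solutions with $y''=0$, so that
\begin{equation}\label{roots}
S(p)=S_3\,(p-p_1)(p-p_2)(p-p_3).
\end{equation}

Now replace all functions by their Taylor series at the origin, regarded as elements of $\CC[[x,y]]$. The differentials $du_i(0)=dy-p_i(0)\,dx$ are pairwise independent. Let $K_i\subset\CC((u_i))$ be the field generated over $\CC$ by $u_i$, the components of $\Gamma_i$, and all their derivatives.

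\begin{proposition}\label{rational}
If the polynomial $S$ is nonzero at the origin, then $K_1K_2=K_1K_3=K_2K_3$.
\end{proposition}

\begin{proof}
By symmetry, it suffices to show that $K_3\subset L:=K_1K_2$. The field $L$ is closed under the partial derivatives in the coordinates $(u_1,u_2)$. By \eqref{meet} and \eqref{lines} it contains $x,y,X,Y$. So it contains the entries of the Jacobian matrix $\partial(x,y)/\partial(u_1,u_2)$, and is therefore closed under $\partial_x$ and $\partial_y$. In particular, all $S_j$ lie in $L$.

By \eqref{roots} we have $S_3\ne0$. The formulas
\begin{equation}\label{third}
\begin{aligned}
p_3&=-\frac{S_2}{S_3}-p_1-p_2, &\qquad u_3&=y-p_3x,\\
P_3&=\frac{Y_x+p_3Y_y}{X_x+p_3X_y}, &\qquad Q_3&=Y-P_3X
\end{aligned}
\end{equation}
show that $p_3,u_3,P_3,Q_3\in L$. Finally, if a series $f(u_3)$ lies in $L$, then so does $f'(u_3)=\partial_yf/\partial_yu_3$.
\end{proof}

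We also need a unique continuation property. In the holomorphic case it follows from the identity theorem. In the real case it requires no smoothness.

\begin{lemma}\label{spread}
Let $U,\W,h$ be as in Theorem \ref{top}. If $h$ agrees with a projective map $g$ on a nonempty open set, then $h=g$ on $U$.
\end{lemma}

\begin{proof}
Let $O$ be the interior of $\{h=g\}$, and suppose that $O\neq U$. Then there is an open disc $B\subset O$ with $\overline B\subset U$ and with a boundary point $z\notin O$. At least two of the leaves through $z$, say the first and the second, meet $B$. The same holds for all $z'$ near $z$. For $i=1,2$, the map $h$ takes the $i$-th leaf through $z'$ into a line, and this line must be $g(\ell_i(z'))$. Intersecting the two lines gives $h(z')=g(z')$. Thus $z\in O$, a contradiction.
\end{proof}

\section{Valuations and the proof of Gronwall's conjecture}

We work in the setting of Theorem \ref{fields}. Put
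$$R:=K_1\otimes_kK_2,\qquad L:=K_1K_2.$$
The derivations $\partial_u$ and $\partial_v$ act on $R$ through the first and the second factor, respectively. The first lemma is a standard argument of differential algebra, cf.\ \cite[Chapter 1]{PS}.

\begin{lemma}\label{simple}
A nonzero ideal of $R$ which is stable under $\partial_u$, or stable under $\partial_v$, equals $R$.
\end{lemma}

\begin{proof}
Let the ideal be stable under $\partial_u$. Choose in it a nonzero element $a=\sum_{j=1}^rf_j\otimes g_j$ with $r$ minimal. Then the $g_j$ are linearly independent over $k$, and we may assume $f_1=1$. The element $\partial_ua=\sum_{j\ge2}f_j'\otimes g_j$ of the ideal is shorter, hence zero. So all $f_j$ lie in $k$, and $a=1\otimes g$ is a unit. The other case is symmetric.
\end{proof}

Applying the lemma to the kernel of the multiplication map $R\to L$, we see that this map is injective. From now on $R$ is a subring of $L$, and $L=\Frac R$.

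The next lemma is a version of the theorem of Rosenlicht and Sweedler on the units of a tensor product, see \cite{sweedler}.

\begin{lemma}\label{valuation}
Suppose that $m\in L^*$ is not a product of an element of $K_1$ and an element of $K_2$. Then there is a prime ideal $\p\subset R$ such that $R_\p$ is a discrete valuation ring and $m$ has nonzero valuation.
\end{lemma}

\begin{proof}
Choose subfields $K_i^0\subset K_i$, finitely generated over $k$, such that $m$ lies in the fraction field of $R^0:=K_1^0\otimes_kK_2^0$. Let $Z_i$ be a normal projective variety with function field $K_i^0$. Then $m$ is a rational function on the normal variety $Z_1\times Z_2$.

Some component of the divisor of $m$ dominates both factors. Otherwise this divisor would have the form $E_1\times Z_2+Z_1\times E_2$. For a general point $(a_1,a_2)$, the function
$$\frac{m(z_1,z_2)}{m(z_1,a_2)\,m(a_1,z_2)}$$
would then have neither zeros nor poles. It would be constant, contrary to the assumption.

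The generic point of such a component is a prime $\p^0$ of $R^0$. The ring $R^0_{\p^0}$ is a discrete valuation ring. If $t$ is a uniformizer, then $m$ is a unit times $t^r$, with $r\ne0$. Let $\kappa$ be the residue field.

It remains to pass from $R^0$ to $R$. The ring
$$R\otimes_{R^0}\kappa=K_1\otimes_{K_1^0}\kappa\otimes_{K_2^0}K_2$$
is nonzero, and it is reduced because the characteristic is zero. Choose a minimal prime of it, and let $\p\subset R$ be the corresponding prime over $\p^0$. Then $R_\p/tR_\p$ is the localization of a reduced ring at a minimal prime, so it is a field. Thus $t$ generates the maximal ideal of $R_\p$.

The derivation $\partial_u$ preserves $R_\p$ and maps $t^jR_\p$ into $t^{j-1}R_\p$. So the proper ideal $\bigcap_jt^jR_\p$ is stable under $\partial_u$. By Lemma \ref{simple} its intersection with $R$ is zero, and hence the ideal is zero. Therefore every nonzero element of $R_\p$ is a unit times a power of $t$. So $R_\p$ is a discrete valuation ring, and $m$ has valuation $r$.
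\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
Since $w\in K_3\subset L$, both $w_u$ and $w_v$ lie in $L^*$. Suppose that $m=w_u/w_v$ is not a product. Take $\p$ from Lemma \ref{valuation}, with uniformizer $t$ and valuation $\nu:L^*\to\mathbb Z$, $\nu(t)=1$. The hypotheses are symmetric in $u$ and $v$, so we may assume that
\begin{equation}\label{ineq}
\nu(w_u)>\nu(w_v).
\end{equation}

Both $\partial_u$ and $\partial_v$ preserve $R_\p$. If $\partial_ut$ were divisible by $t$, then $\p=R\cap tR_\p$ would be stable under $\partial_u$, contradicting Lemma \ref{simple}. Hence $\partial_ut$ is a unit of $R_\p$, and likewise $\partial_vt$. Writing an element as a unit times a power of $t$, we obtain
\begin{equation}\label{drop}
\nu(\partial_ua)=\nu(\partial_va)=\nu(a)-1\qquad\text{for all } a\in L^*\text{ with }\nu(a)\ne0 .
\end{equation}

Let $a\in K_3^*$. Then $\partial_ua=a'w_u$ and $\partial_va=a'w_v$, where $a'=da/dw$. If $\nu(a)\ne0$, then \eqref{drop} contradicts \eqref{ineq}. So $\nu$ vanishes on $K_3^*$, and $K_3\subset R_\p$. In particular $w\in R_\p$, so that $\nu(w_v)\ge0$. By \eqref{ineq},
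$$e:=\nu(w_u)+1\ge2.$$

Let $R'\subset R_\p$ be the ring generated by $K_2$ and $K_3$. The derivation
$$\delta:=w_u^{-1}\partial_u$$
vanishes on $K_2$ and acts on $K_3$ as $d/dw$. Hence $\delta R'\subset R'$. By \eqref{drop},
$$\nu(\delta a)=\nu(a)-e\qquad\text{for all nonzero } a\in R'\text{ with }\nu(a)>0.$$
Since $\nu\ge0$ on $R'$, repeated application of $\delta$ to such an element must reach valuation exactly $0$. Thus $e$ divides $\nu(a)$ for every nonzero $a\in R'$.

But $\Frac R'=K_2K_3=L$. So $e$ divides $\nu(t)=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varphi,\psi$ be inequivalent linearizations. For each $g\in PGL_3$, the interior of $\{\psi=g\circ\varphi\}$ is closed. This follows from Lemma \ref{spread} applied in small charts, or from the identity theorem. Since the surface is connected, this interior is empty. Hence in every chart of Section 2 the points where $S\ne0$ are dense.

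At such a point, Proposition \ref{rational} and Theorem \ref{fields} apply to the Taylor series of $(u,v,w)=(u_1,u_2,u_3)$. They show that the Taylor series of $w_u/w_v$ is a product of a series in $u$ and a series in $v$. So the Blaschke curvature vanishes at this point. By continuity it vanishes everywhere, and $\W$ is hexagonal.
\end{proof}

\section{Regularity of continuous linearizations}

In this section we prove Theorem \ref{top}. Assume that $h$ is not projective. By Lemma \ref{spread}, it is not projective on any open set. By invariance of domain, $h$ is a homeomorphism onto an open set, and the images of the leaves form a continuous linear $3$-web there.

We show in five steps that $\W$ and $h$ are analytic near an arbitrary point. That a homeomorphism between {\em smooth} $3$-webs is smooth is known from the work of Dufour, see \cite{DJ}. Here the smoothness of the webs must be proved as well.

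We use the coordinates and the notation \eqref{lines}. All function spaces are local. For an integer $k\ge1$, the space $W^{k,\infty}$ consists of the functions with Lipschitz derivatives of order $k-1$.

\smallskip
\noindent{\bf 1. The dual curves are Lipschitz.}
For some $\eta>0$ and all small $u$, the segments $y=p_i(u)x+u$, $|x|\le\eta$, lie in $U$. They are pairwise disjoint, so
$$|p_i(u)-p_i(u')|\le|u-u'|/\eta.$$
Hence $(x,u_i)$ is a bi-Lipschitz chart near the origin, and $1+xp_i'\ge1/2$ almost everywhere for $|x|\le\eta/2$. By \eqref{meet}, each pair $(u_i,u_j)$, $i\ne j$, is also a bi-Lipschitz chart. The same holds for the image web, whose leaves are labelled by $Q_i$. In particular, $P_i$ is a Lipschitz function of $Q_i$.

The functions $Q_i(u_i)$ are continuous and injective, hence monotone. Let $u,u',s$ be small, and put $\varepsilon=|u-u'|$. Take the point with $u_1=u$, $u_3=s$, and the point with $u_1=u'$ on the same leaf of the second foliation. At the latter point $|u_3-s|\le C\varepsilon$. Since $Q_1$ is a Lipschitz function of $(Q_2,Q_3)$, we get
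$$|Q_1(u)-Q_1(u')|\le C\,|Q_3(s+C\varepsilon)-Q_3(s-C\varepsilon)|,$$
with $C$ independent of $u,u',s$. Integrate in $s$ over a fixed small interval. As $Q_3$ is monotone, the integral of the right-hand side is $O(\varepsilon)$. So $Q_1$ is Lipschitz.

The same argument applies to $Q_2$, $Q_3$ and the inverse functions. Thus all $\Gamma_i$ are Lipschitz, and $h$ is bi-Lipschitz, on a small disc $V$ centered at the origin. In what follows, leaves are taken in $V$.

\smallskip
\noindent{\bf 2. The map is more regular than the dual curves.}
Differentiating \eqref{lines}, we get almost everywhere
\begin{equation}\label{theta}
dY-P_i\,dX=\theta_i\,(dy-p_i\,dx),\qquad \theta_i:=\frac{P_i'X+Q_i'}{p_i'x+1}.
\end{equation}
Up to a factor, the only linear relation between the three forms $dy-p_i\,dx$ has coefficients $p_2-p_3$, $p_3-p_1$, $p_1-p_2$. The forms $dY-P_i\,dX$ satisfy the analogous relation. Therefore
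\begin{equation}\label{lambda}
\frac{P_2-P_3}{p_2-p_3}\,\theta_1=\frac{P_3-P_1}{p_3-p_1}\,\theta_2=\frac{P_1-P_2}{p_1-p_2}\,\theta_3=:\lambda .
\end{equation}

We claim: {\em if each $\Gamma_i$ is of class $W^{k,\infty}$ near $u_i(z)$, then $\theta_i\in W^{k,\infty}$ and $h\in W^{k+1,\infty}$ near $z$.}

Indeed, by \eqref{meet}, the map $h$ and the bi-Lipschitz changes between the charts of Step 1 are of class $W^{k,\infty}$. Work in the chart $(u_1,u_2)$. The first expression in \eqref{lambda} is a rational function of $\Gamma_1'(u_1)$ and of functions of class $W^{k,\infty}$, with denominator bounded away from zero. Differentiation in $u_2$ does not affect $\Gamma_1'(u_1)$. So the weak derivative $\partial\lambda/\partial u_2$ lies in $W^{k-1,\infty}$, where $W^{0,\infty}=L^\infty$. The second expression gives the same for $\partial\lambda/\partial u_1$. Hence $\lambda$, and with it each $\theta_i$, lies in $W^{k,\infty}$. Solving \eqref{theta} for $dX$ and $dY$ proves the claim.

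For $k=1$ we conclude that $dh$ is Lipschitz on $V$. It is invertible everywhere, because $h^{-1}$ is Lipschitz. So $\theta_i=Y_y-P_iX_y$ is continuous and nowhere zero. By Fubini's theorem and continuity, for almost every $u$ the relation
\begin{equation}\label{relation}
\theta_i=-p_i'(u)\,x\theta_i+P_i'(u)\,X+Q_i'(u)
\end{equation}
holds at all points of the leaf $\{u_i=u\}$.

\smallskip
\noindent{\bf 3. Regular leaves are dense.}
Call a leaf of the $i$-th foliation {\em regular} if the functions $x\theta_i$, $X$, $1$ are linearly independent on it. Independence can be tested at three points. So the labels of the regular leaves form an open set $G_i\subset u_i(V)$. We show that $G_i$ is dense.

Suppose that an interval of labels contains no regular leaf. On each leaf, $1$ and $X$ are independent. So on the leaves in question $x\theta_i$ lies in their span, and on almost all of them so does $\theta_i$, by \eqref{relation}. Then $\theta_i,x\theta_i$ form a basis of this span. This means that
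$$\theta_i=\frac1{cx+d},\qquad X=\frac{ax+b}{cx+d}$$
with constants depending on the leaf. Let $D=D_{p_i}$ be the derivative along the leaf. We see that $DX/\theta_i^2$ is constant on the leaf.

At every point where $dh$ is differentiable, the polynomial \eqref{S} is defined and satisfies \eqref{roots}. At such a point $DY=P_i\,DX$, $D^2Y=P_i\,D^2X$ and $D\theta_i=DY_y-P_i\,DX_y$. Differentiating \eqref{S} in $p$, we find
\begin{align*}
S'(p_i)&=X_y\,D^2Y-Y_y\,D^2X+2\,(DX\cdot DY_y-DY\cdot DX_y)\\
&=-\theta_i\,D^2X+2\,DX\cdot D\theta_i=-\theta_i^3\,D\bigl(DX/\theta_i^2\bigr).
\end{align*}
So $S'(p_i)=0$ almost everywhere on an open set. The three roots in \eqref{roots} are distinct, and therefore $S=0$ almost everywhere on this set.

Fix a slope $p$. Along almost every segment of slope $p$ in this set, the nonvanishing Lipschitz vector $D_ph$ is almost everywhere parallel to its derivative. Its direction is then constant, so $h$ maps the segment into a line. By continuity this holds for all segments. Thus $h$ is projective on an open set, a contradiction.

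\smallskip
\noindent{\bf 4. Smoothness at regular leaves.}
Put
$$\Omega:=\{z\in V:\ u_i(z)\in G_i\ \text{for } i=1,2,3\}.$$
On a leaf of one foliation, each of the other two labels is a topological coordinate. So the open set $\Omega$ meets every regular leaf in a dense subset.

We prove by induction on $k$ that $\Gamma_i\in W^{k,\infty}$ on $G_i$ for $i=1,2,3$. The case $k=1$ is Step 1. Assume the statement for $k$. By Step 2, $\theta_i$ and $X$ are of class $W^{k,\infty}$ on $\Omega$.

On a given regular leaf, choose three points of $\Omega$ at which the vectors $(x\theta_i,X,1)$ are independent. Let $x_1,x_2,x_3$ be their abscissas. For nearby labels $u$, evaluate \eqref{relation} at the three points $(x_j,\,p_i(u)x_j+u)$. For almost all $u$ this is a nondegenerate linear system for $\Gamma_i'(u)$. Its coefficients and right-hand side are of class $W^{k,\infty}$ in $u$. Hence $\Gamma_i\in W^{k+1,\infty}$, which completes the induction.

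Thus the two webs are $C^\infty$ on $\Omega$ and $h(\Omega)$, and $h|_\Omega$ is a $C^\infty$ diffeomorphism.

\smallskip
\noindent{\bf 5. Analyticity at all leaves.}
By Theorem \ref{main}, the two webs are hexagonal on $\Omega$ and $h(\Omega)$. By the Graf--Sauer theorem, their slopes are locally algebraic functions of the labels. A $C^\infty$ algebraic function is analytic \cite[Section 8.1]{BCR}. So both webs are analytic there, and so are their first integrals \eqref{sum}. By Remark \ref{exceptional}, $h$ is analytic on $\Omega$. Hence $\Gamma_i$ is analytic on $G_i$.

Now take an arbitrary leaf, say of the third foliation. It contains a point $z$ with $u_1(z)\in G_1$ and $u_2(z)\in G_2$. By \eqref{meet}, the bi-Lipschitz chart $(u_1,u_2)$ and the map $h$ are analytic near $z$. Since $h$ is not projective there, $S_3\not\equiv0$. Moving $z$ slightly along the leaf, we may assume that $S_3$ does not vanish identically on the vertical line through $z$.

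On this line, $p_3$ is continuous, and it is meromorphic by \eqref{third}. So it is analytic in $y$. By \eqref{third}, the same holds for $u_3,P_3,Q_3$. The function $y\mapsto u_3$ is bi-Lipschitz, so its inverse is analytic too. Thus $\Gamma_3$ is analytic near $u_3(z)$. It follows that $\W$ and $h$ are analytic on $V$.

\begin{proof}[Proof of Theorem \ref{top}]
By Steps 1--5, $\W$ is analytic and $h$ is an analytic diffeomorphism on all of $U$. By Theorem \ref{main} and the Graf--Sauer theorem, there is a nonzero cubic form $E$ on the dual plane such that $E(\ell_i(z))=0$ for $i=1,2,3$ and all $z$ in some open set. Since $U$ is connected, these identities hold on $U$ by analytic continuation.
\end{proof}

\section{Uniqueness in higher dimension}

Let $n\ge3$, and let $\varphi,\tilde\varphi$ be inequivalent linearizations of an $(n+1)$-web on $(\CC^n,0)$. As in \eqref{lines}, we choose affine coordinates centered at $\varphi(0)$ and $\tilde\varphi(0)$ in which the equations of all the hyperplanes can be solved for the last coordinate. We take for $u_i$ the constant term of the $i$-th equation for $\varphi$. Let $K_i\subset\CC((u_i))$ be the differential field generated over $\CC$ by the coefficients of the $i$-th equations for $\varphi$ and $\tilde\varphi$.

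\begin{proposition}\label{rationaln}
If the web is not reducible, then each of the fields $K_0,\dots,K_n$ is contained in the compositum of the others.
\end{proposition}

\begin{proof}
By symmetry, it suffices to show that $K_0\subset L:=K_1\cdots K_n$. Use the coordinates $u_1,\dots,u_n$, and write $u_0=w$, $\partial_a=\partial/\partial u_a$, $w_a=\partial_aw$. No $w_a$ vanishes at $0$. The field $L$ is closed under all $\partial_a$. By Cramer's rule it contains the components of $\varphi$ and $\tilde\varphi$.

Let $\nabla^0$ be the pull-back by $\varphi$ of the standard affine connection. The coordinate hypersurfaces are totally geodesic, so $\nabla^0_{\partial_a}\partial_b$ lies in the span of $\partial_a,\partial_b$. There is a unique $1$-form $\alpha$ for which the connection
$$\nabla_\xi\zeta:=\nabla^0_\xi\zeta+\alpha(\xi)\zeta+\alpha(\zeta)\xi$$
satisfies $\nabla_{\partial_a}\partial_a=0$ for all $a$. It has the same unparameterized geodesics as $\nabla^0$, and
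$$\nabla_{\partial_a}\partial_b=g_{ab}\,\partial_a+g_{ba}\,\partial_b\quad(a\ne b),\qquad g_{ab}\in L.$$
With $B:=\alpha\otimes\alpha-\nabla^0\alpha$, its curvature is
\begin{equation}\label{R}
\mathcal R(\partial_a,\partial_b)\partial_c=B_{bc}\,\partial_a-B_{ac}\,\partial_b+(B_{ba}-B_{ab})\,\partial_c .
\end{equation}
For distinct $a,b,c$, comparing the coefficients of $\partial_a$ gives
\begin{equation}\label{B}
B_{bc}=g_{ab}g_{bc}+g_{ac}g_{cb}-g_{ab}g_{ac}-\partial_bg_{ac}.
\end{equation}

Define $\tilde\nabla,\tilde g,\tilde B$ in the same way from $\tilde\varphi$, and put $s_{ab}:=\tilde g_{ab}-g_{ab}\in L$. The level sets of $w$ are totally geodesic for both connections. Hence the quadratic form
$$\nabla dw-\tilde\nabla dw=2\sum_{a<b}(w_as_{ab}+w_bs_{ba})\,du_a\,du_b$$
is divisible by $dw$. It contains no squares $du_a^2$, while all $w_a\neq0$. So it is zero:
\begin{equation}\label{skew}
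w_as_{ab}+w_bs_{ba}=0 .
\end{equation}
Join $a,b\in\{1,\dots,n\}$ by an edge if $s_{ab}\not\equiv0$. The resulting graph has at least one edge, since the linearizations are inequivalent.

Suppose that the graph is disconnected. Let $I$ be a component with $|I|\ge2$, let $\{a,b\}$ be any edge in $I$, and let $j\notin I$. The two connections agree on the totally geodesic coordinate surfaces tangent to $\partial_b,\partial_j$. By \eqref{R}, the curvature of these surfaces determines $2B_{jb}-B_{bj}$ and $2B_{bj}-B_{jb}$. So $\tilde B_{bj}=B_{bj}$ and $\tilde B_{jb}=B_{jb}$.

Now subtract the equations \eqref{B} for the two connections, first for the triple $(a,b,j)$ and then for $(a,j,b)$. This gives
$$s_{ab}(g_{bj}-g_{aj})=0,\qquad s_{ab}(g_{bj}-g_{aj})-\partial_js_{ab}=0 .$$
Thus $\partial_js_{ab}=0$, and likewise $\partial_js_{ba}=0$. By \eqref{skew} and the connectedness of $I$, all ratios $w_a/w_b$ with $a,b\in I$ depend only on the variables $u_I=(u_i)_{i\in I}$. Therefore $w$ is a function of $f(u_I):=w(u_I,0)$ and of the remaining coordinates. Solving for $f(u_I)$ shows that the web is reducible, a contradiction.

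So the graph is connected, and \eqref{skew} shows that all ratios $w_a/w_b$ lie in $L$. The foliation $\{w=\mathrm{const}\}$ is then given by a $1$-form with coefficients in $L$. Hence the coefficients of its hyperplanes in both linearizations lie in $L$, and $w$ is one of them. Since $d/dw=w_1^{-1}\partial_1$ on functions of $w$, we get $K_0\subset L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
The case $n=2$ is Theorem \ref{main}. Let $n\ge3$, and suppose that the web is not reducible and has two inequivalent linearizations.

Let $k$ be an algebraic closure of $\Frac\CC[[u_3,\dots,u_n]]$, and regard holomorphic germs as elements of $k[[u_1,u_2]]$. Put $w^0:=w(0,0,u_3,\dots,u_n)\in k$. By Taylor's formula, $K_0\subset k((w-w^0))$, compatibly with differentiation. The fields $K_3,\dots,K_n$ lie in $k$. So, by Proposition \ref{rationaln}, the fields $kK_1$, $kK_2$, $kK_0$ satisfy the hypotheses of Theorem \ref{fields} with the series $u_1$, $u_2$, $w-w^0$.

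It follows that $\partial_1\partial_2\log(w_1/w_2)\equiv0$. Hence all $3$-webs obtained by fixing $u_3,\dots,u_n$ are hexagonal. The same argument applies to every triple of indices, so the web is hexagonal.
\end{proof}

\end{document}
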